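\documentclass[10pt]{article}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\newcommand{\di}{\mathrm{d}}
\newcommand{\ep}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}

\noindent{\LARGE\bf Secular growths and the Boltzmann equation at all orders of renormalised perturbation theory\par}
\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\bf Abstract}\ \
If the spatial cutoff of an interaction is removed before the large time limit, perturbation theory at nonzero density develops secular growths. The leading ones have long been expected to add up to a solution of a kinetic equation. We prove this at all orders for the renormalised massive $\lambda\phi^4$ theory in four dimensions, with no ultraviolet or volume cutoff. The background is a homogeneous quasifree state with an arbitrary Schwartz occupation number, and may be far from equilibrium. Once the time dependent thermal mass is kept in the propagators, the term of order $N$ in the expectation value of a local observable is $c_Nt^{N/2}+O(t^{(N-1)/2+\delta})$ for every $\delta>0$. The odd coefficients vanish. The even ones form a series in $\lambda^2t$ with positive radius of convergence. Its sum is the quasifree state whose occupation number solves the nonlinear relativistic Boltzmann equation for bosons. As applications, we compute the weak coupling limit of the truncated series and we characterise Bose--Einstein distributions by the absence of the leading growths.

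\section{Introduction}

In four spacetime dimensions, interacting quantum fields are known only as renormalised power series in a coupling constant $\lambda$. If the background state has a nonzero particle density, the coefficients of these series may grow with time, so that no truncation stays accurate. Such terms are called \emph{secular}.

Galanda, Pinamonti and Sangaletti \cite{GPS} proved that secular terms are absent, at every order and for a large class of states, when the interaction has compact spatial support. They also exhibited growing terms of first and second order when the spatial cutoff is removed before the large time limit. In this order of limits, which is the one that describes a homogeneous medium, perturbative return to equilibrium can fail \cite{DFP}. Two questions are left open: how fast does the term of order $N$ grow, and what do the growing terms add up to?

The expected answer is that the leading terms are powers of $\lambda^2t$ and are resummed by a Boltzmann equation. This expectation underlies much of nonequilibrium field theory, see e.g.\ \cite{CH,BVW,Ber,Akh}. The closest mathematical work for relativistic fields is by Hollands and Leiler \cite{HL}. They derive an exact equation for the occupation numbers in two spacetime dimensions, and reach a kinetic equation by assuming that certain limits exist and can be interchanged. For nonrelativistic quantum gases, the leading graphs are analysed in \cite{Hug,LS09}, a conditional derivation is given in \cite{ESY}, and term by term convergence for classical statistics is proved in \cite{BCEP}. Beyond perturbation theory, the damping of equilibrium correlations is known for the lattice nonlinear Schr\"odinger equation \cite{LS11} and for lattice fermions \cite{MNST}. Deng and Hani \cite{DH1,DH2} derived the wave kinetic equation from the classical cubic Schr\"odinger equation. To our knowledge, no result covers a renormalised relativistic field, even order by order.

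The aim of this work is to answer both questions for the massive $\lambda\phi^4$ theory on four dimensional Minkowski spacetime. Theorem \ref{th:main} gives the leading growth at every order, with a power saving in the error, and identifies it with a Taylor coefficient of the solution of the Boltzmann equation. No factorisation of correlations at positive times is assumed. As is customary at nonzero density, the thermal mass is not expanded (see \cite{DHP} for the equilibrium case). Section \ref{se:toy} explains why. Corollary \ref{co:kin} gives the limit $\lambda\to0$ at fixed $\lambda^2t$, and Corollary \ref{co:eq} treats equilibrium backgrounds, for which no resummation is needed. The results are perturbative. Our constants depend on the order, and nothing is claimed about the convergence of the full series.

We work in perturbative algebraic quantum field theory \cite{EG,BF}. The proof has three ingredients. First, the wave front set condition makes the renormalised Hamiltonian of Fredenhagen and Lindner \cite{FL} regular enough to dispose of all ultraviolet questions. Second, we estimate a graph as a product of operators, one for each vertex, in an order unrelated to time. This is close in spirit to the tensor estimates of \cite{DNY}, and the operator bounds are smoothing estimates in the sense of \cite{Kato}. They tolerate a time dependent mass, but they fail for nearly forward scattering. Third, we cut the graph at its nearly forward vertices and recover the loss from a cancellation and a counting argument. That chains and ladders of small momentum transfer require cancellations is known from \cite{DH1,DH2}.

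Section \ref{se:setting} describes the dynamics and the kinetic equation. Section \ref{se:main} states and proves the main theorem, and Section \ref{se:appl} contains the applications. Oscillatory integrals and a lemma on graphs are collected in the appendix.

\subsection{Simple toy model - two kinds of secular terms}\label{se:toy}

Consider one mode whose occupation number relaxes as $n(t)=e^{-\lambda^2t}$ and whose frequency is shifted by $\lambda n(t)$. The expansion of $n(t)$ contains the powers $\lambda^Nt^{N/2}$, which record the relaxation. The expansion of the phase $\exp(-i\lambda\int_0^tn)$ contains the much larger powers $\lambda^Nt^N$, although the phase has modulus one. This second mechanism is the one at work in the toy model of \cite{GPS}. A constant counterterm does not remove it, since the remaining phase $\lambda^3t^2/2+\dots$ still produces $\lambda^Nt^{2N/3}$. To see the relaxation, one should keep the whole time dependent shift in the exponent.

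\section{Perturbative dynamics in the adiabatic limit}\label{se:setting}

\subsection{The interacting time evolution}

Let $m>0$ and $E(p)=\sqrt{|p|^2+m^2}$ for $p\in\mathbb R^3$, and write $\jb{x}=\sqrt{1+|x|^2}$. The free field is $\phi=\phi_++\phi_-$, where
\[
\phi_-(t,x)=\int\frac{a(p)\,e^{-iE(p)t+ip\cdot x}}{(2\pi)^{3/2}\sqrt{2E(p)}}\,\di p,\qquad \phi_+=\phi_-^*,\qquad [a(p),a^*(q)]=\delta(p-q).
\]
Time and space translations are denoted by $\tau_t$ and $\alpha_x$. The algebra $\cA$ of local observables consists of finite sums of terms $\int u(x_1,\dots,x_r){:}\phi(x_1)\cdots\phi(x_r){:}$. Here $u$ is a compactly supported distribution whose wave front set avoids $\overline V_+^{\,r}\cup\overline V_-^{\,r}$, where $\overline V_\pm$ are the closed light cones.

The {\bf interaction} is
\[
V=\lambda\int\chi(t)h(x)\mathcal L_I\,\di t\,\di x,\qquad \mathcal L_I=-\frac1{4!}{:}\phi^4{:}-\frac\mu2{:}\phi^2{:},\qquad\mu\in\mathbb R .
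\]
The real smooth function $\chi$ vanishes for $t<-2$ and equals $1$ for $t>-1$, and $h\in C_0^\infty(\mathbb R^3)$ is real. We fix any Epstein--Glaser time ordered products that are translation covariant, unitary and compatible with $\phi\to-\phi$. They define the Bogoliubov map $R_V$ and the {\bf interacting dynamics} $\tau_t^V$ on $\cA[[\lambda]]$, with $\tau_t^VR_V(F)=R_V(\tau_tF)$ for $t\ge0$ and $F$ supported where $\chi=1$. By \cite[Theorem 1 and Section 3]{FL},
\begin{equation}\label{eq:FL}
\tau_t^V(A)=\sum_{k\ge0}i^k\int_{0<t_1<\dots<t_k<t}[\tau_{t_1}K_h,[\dots,[\tau_{t_k}K_h,\tau_tA]\dots]]\,\di t_1\cdots\di t_k,\qquad K_h=-\lambda R_V\big(\mathcal L_I(\dot\chi h)\big).
\end{equation}

\begin{defn}
A Wick monomial $\int A(\mathbf p;\mathbf q)\,a^*(p_1)\cdots a^*(p_r)a(q_1)\cdots a(q_s)\,\di\mathbf p\,\di\mathbf q$ is {\bf tame} if its kernel is smooth and, for every multi-index $\alpha$ and every $L$, there are $C,M$ with
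\[
|\partial^\alpha A(\mathbf p;\mathbf q)|\le C\min\big(\jb{\mathbf p}^{-L}\jb{\mathbf q}^M,\ \jb{\mathbf q}^{-L}\jb{\mathbf p}^M\big).
\]
It is {\bf even} if $r+s$ is even. The span of the tame monomials is denoted by $\cT$.
\end{defn}

For $A\in\cT$ put $\mathbf A=\int\alpha_x(A)\,\di x$, which multiplies each kernel by $(2\pi)^3\delta(\sum p_i-\sum q_j)$. Let $D_A=i[\mathbf A,\cdot\,]$, and let $D_0$ be the generator of $\tau_t$. Fix a real $f\in C_0^\infty(\mathbb R^3)$ with $\int f=1$.

\begin{lem}\label{le:tame}
(i) $\cT$ is a $*$-algebra which contains $\cA$. It is invariant under $D_0$ and $D_A$, and $[D_0,D_A]=D_{D_0A}$, $[D_B,D_A]=D_{D_BA}$ for $A,B\in\cT$.

(ii) At each order, $K=-\lambda R_V(\mathcal L_I(\dot\chi f))=\sum_{j\ge1}\lambda^jK_j$ and $\tau_t^V(A)$, for $A\in\cA$ and fixed $t$, are independent of $h$ once $h=1$ on a large ball. In this {\bf adiabatic limit} $\tau^V_t=e^{t(D_0+D_K)}$, and the $K_j$ are even and self-adjoint.
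\end{lem}

\begin{proof}
(i) Up to powers of $E$, a kernel of an element of $\cA$ is the restriction of $\hat u$ to points where the creation momenta lie on one mass shell and the annihilation momenta on the opposite one. The derivatives of $\hat u$ are polynomially bounded. They decrease rapidly in a conic neighbourhood of $\overline V_+^{\,r}\cup\overline V_-^{\,r}$, hence wherever $\jb{\mathbf p}/\jb{\mathbf q}$ is sufficiently large or sufficiently small. Elsewhere the polynomial bound suffices.

By Wick's theorem, the kernels of $AB$ are integrals over $\mathbf k$ of $A(\mathbf p;\mathbf q,\mathbf k)B(\mathbf k,\mathbf p';\mathbf q')$. With all its derivatives, this function decreases rapidly in $(\mathbf p,\mathbf p',\mathbf k)$ at the price of a power of $\jb{(\mathbf q,\mathbf q')}$. The same holds with creation and annihilation momenta exchanged. So $AB\in\cT$. In $D_AB$ every term has a contraction, and the delta function replaces one contracted momentum by a linear function of the others. This preserves the bounds. The commutator formulas follow from the Jacobi identity.

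(ii) Write $K_h=-\lambda\int R_V(\mathcal L_I(\dot\chi hf(\cdot-y)))\,\di y$. By the causal support properties of $R_V$, the integrand is localised within a fixed distance of $(0,y)$, and it equals $\alpha_y(K)$ if $h=1$ on a ball of fixed radius about $y$. By locality, only $y$ in a bounded set contribute to a given term of \eqref{eq:FL}. This series is therefore the Dyson series of $D_0+D_K$. Evenness and self-adjointness come from the choice of the time ordered products.
\end{proof}

All effects of renormalisation are contained in the $K_j$ with $j\ge2$, and we need no further information about them.

\subsection{Homogeneous states and the Boltzmann equation}

For $n\in\cS=\cS(\mathbb R^3)$, let $\omega_n$ be the quasifree functional on $\cT$ with $\omega_n(a^*(p)a(q))=n(p)\delta(p-q)$ and $\omega_n(aa)=\omega_n(a^*a^*)=0$. If $n\ge0$, it is a translation invariant Hadamard state. The vacuum and the free KMS states are examples.

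Write $E_j=E(p_j)$, $n_j=n(p_j)$ and $\Omega=E_1+E_2-E_3-E_4$. With $p_2=p_3+p_4-p_1$, the {\bf collision operator} is
\begin{equation}\label{eq:C}
\cC[n](p_1)=\frac1{32(2\pi)^5}\int\frac{\delta(\Omega)\,\di p_3\,\di p_4}{E_1E_2E_3E_4}\Big[(1+n_1)(1+n_2)n_3n_4-n_1n_2(1+n_3)(1+n_4)\Big].
\end{equation}
The {\bf Boltzmann equation}, in the kinetic time $\xi$, is
\begin{equation}\label{eq:B}
\partial_\xi n(\xi)=\cC[n(\xi)],\qquad n(0)=n.
\end{equation}
The following is proved in Appendix \ref{ap:B}.

\begin{prop}\label{pr:B}
$\cC$ is a continuous polynomial map of $\cS$, so \eqref{eq:B} has a unique solution in $\cS[[\xi]]$. There is $\xi_*>0$ such that, for $|\xi|<\xi_*$, this series converges to a solution in every norm $\|g\|_L=\sup E^L|g|$.
\end{prop}

For $A\in\cT$ we define the numbers $c_N(A)$ by
\begin{equation}\label{eq:cN}
\omega_{n(\xi)}(A)=\sum_{k\ge0}c_{2k}(A)\,\xi^k,\qquad c_N(A)=0\quad\text{for odd }N.
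\end{equation}

\subsection{Resummation of the thermal mass}

Let $W=\int f(x)\phi_+(0,x)\phi_-(0,x)\,\di x\in\cT$. Then
\[
\mathbf W=\int\frac{a^*(p)a(p)}{2E(p)}\,\di p,\qquad\omega_n(W)=\int\frac{n(p)\,\di p}{(2\pi)^32E(p)}=\tfrac12\,\omega_n({:}\phi^2{:}).
\]
In the state $\omega_t=\omega_n\circ\tau_t^V$, the Hartree shift of the squared mass is $\lambda(\mu+\omega_t(W))$. We move it from the interaction to the free generator.

\begin{defn}
Let $\eta$ be a real continuous function of time. The {\bf mass resummed series} $\omega^\eta_t=\sum_N\lambda^N\omega_t^{\eta,(N)}$ is the solution of
\begin{equation}\label{eq:res}
\partial_t\omega^\eta_t=\omega_t^\eta\circ\Big(D_0+\eta(t)D_W+D_K-\lambda\big(\mu+\omega_t^\eta(W)\big)D_W\Big),\qquad\omega^\eta_0=\omega_n .
\end{equation}
\end{defn}

It is constructed recursively by expanding around $D_0+\eta D_W$, which only multiplies $a(p)$ by a phase. The function $\eta$ is eventually fixed by the {\bf gap equation}
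\begin{equation}\label{eq:gap}
\eta(t)=\lambda\big(\mu+\omega_t^\eta(W)\big).
\end{equation}
Then the two added terms in \eqref{eq:res} cancel. So if \eqref{eq:gap} is solved in formal power series and the phases are expanded, one recovers exactly $\omega_n\circ\tau_t^V$. The resummation does not change the theory. For real $\lambda$ and times up to $T\sim\lambda^{-2}$ we shall find $\eta=O(T^{-1/2})$, and we estimate the series uniformly over all such $\eta$.

\section{Secular effects and the Boltzmann equation}\label{se:main}

\subsection{The main theorem}

For $A=\sum\lambda^jA_j\in\cT[[\lambda]]$, we write $\omega^{\eta,(N)}_t(A)$ for the coefficient of $\lambda^N$ in $\omega^\eta_t(A)$. This includes all products of interacting local fields $R_V(F)$.

\begin{thm}\label{th:main}
Let $n\in\cS$ be nonnegative, $A\in\cT[[\lambda]]$, $N\ge0$ and $\kappa,\delta>0$. There are constants $C,T_0$ such that, for all $T\ge T_0$ and all continuous $\eta$ with $|\eta|\le\kappa T^{-1/2}$ on $[0,T]$,
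\[
\sup_{0\le t\le T}\Big|\,\omega_t^{\eta,(N)}(A)-c_N(A_0)\,t^{N/2}\Big|\le C\,T^{\frac{N-1}2+\delta},
\]
where $c_N$ is determined by the Boltzmann equation through \eqref{eq:cN}.
\end{thm}

In particular, the leading terms do not depend on the switch-on function or on the renormalisation constants.

Throughout the proof we set
\[
\ep=T^{-1/2},\qquad\lambda=\ep z,
\]
and expand in $z$. A series is $O(\ep^a)$ if each coefficient is, uniformly in $\eta$ and in times up to $T$. It is $O(\ep^{a-})$ if it is $O(\ep^{a'})$ for all $a'<a$. The theorem says that $\omega^\eta_t(A)=\omega_{n(\lambda^2t)}(A_0)+O(\ep^{1-})$.

We first remove the first order terms that change the particle number, by a dressing transformation as in \cite{GS}. The number preserving part of $\mathbf K_1$ is $\mathbf Q+\mu\mathbf W$, where $Q\in\cT$ and
\[
\mathbf Q=\frac14\int U\,\delta(p_1+p_2-p_3-p_4)\,a^*(p_1)a^*(p_2)a(p_3)a(p_4)\,\di\mathbf p,\qquad U=\frac{\int\dot\chi(s)e^{is\Omega}\,\di s}{4(2\pi)^3\sqrt{E_1E_2E_3E_4}} .
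\]
In the other monomials of $\mathbf K_1$, the energy transfer is, up to a sign, either a sum of energies or
\[
E_1+E_2+E_3-E(p_1+p_2+p_3)\ge\frac{4m^2}{E_1+E_2+E_3}.
\]
Division by these functions preserves tameness. Hence there is an even $B\in\cT$ with $D_{K_1+D_0B}=D_Q+\mu D_W$. By Lemma \ref{le:tame},
\begin{equation}\label{eq:dress}
e^{-\lambda D_B}(D_0+D_K)e^{\lambda D_B}=D_0+\lambda D_Q+\lambda\mu D_W+D_{K'},\qquad K'\in\lambda^2\cT[[\lambda]]\text{ even}.
\end{equation}
The theorem is thereby reduced to the following statement.

\begin{prop}\label{pr:red}
Let $H(t)=\sum_{j\ge1}z^jH_j(t)$, and let $\tilde\omega_t$ solve
\begin{equation}\label{eq:red}
\partial_t\tilde\omega_t=\tilde\omega_t\circ\big(D_0+\eta D_W+\lambda D_Q-\lambda\tilde\omega_t(W)D_W+D_{H(t)}\big),\qquad\tilde\omega_0=\omega_n\circ e^{\lambda D_B}.
\end{equation}
Suppose that, for $j\le N$, $H_j(t)$ is a combination of finitely many fixed even elements of $\cT$ with coefficients $O(\ep^{2-})$. Then, for $A\in\cT$ and up to order $z^N$,
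\[
\tilde\omega_t(A)=\omega_{n(\lambda^2t)}(A)+O(\ep^{1-}).
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{th:main}]
Put $\tilde\omega_t=\omega^\eta_t\circ e^{\lambda D_B}$ and $W'=e^{-\lambda D_B}W-W\in\lambda\cT[[\lambda]]$. By \eqref{eq:res} and \eqref{eq:dress}, equation \eqref{eq:red} holds with
\[
H(t)=K'+\big(\eta(t)-\lambda\mu-\lambda\tilde\omega_t(W+W')\big)W'-\lambda\tilde\omega_t(W')W .
\]
Every term carries two factors $\ep$, and $H_j$ involves $\tilde\omega_t$ only at orders below $j$. By induction on $N$, Proposition \ref{pr:red} applies at all orders. Finally, $\omega_t^\eta(A)=\tilde\omega_t(e^{-\lambda D_B}A)=\tilde\omega_t(A_0)+O(\ep)$.
\end{proof}

The rest of this section proves Proposition \ref{pr:red}.

\subsection{Graph expansion and dressed propagators}\label{se:graphs}

Let
\[
E_\theta=E+\frac{\theta}{2E},\qquad\Phi_s(p)=\int_0^{\max(s,0)}E_{\eta(s')}(p)\,\di s' .
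\]
For $s,s'\ge0$ we have $\Phi_s-\Phi_{s'}=(s-s')E_\theta$, where $\theta$ is the mean of $\eta$ between $s'$ and $s$. We take $T$ so large that $\kappa\ep\le m^2/2$, and write $\Omega_\theta$ for $\Omega$ computed with $E_\theta$.

Regard $e^{\lambda D_B}$ as an evolution during the interval $[-1,0]$. Expand \eqref{eq:red} in nested commutators and apply Wick's theorem. At each order we get a finite sum of connected graphs, with the following vertices:
\begin{itemize}
\item the {\bf root}, a monomial of $A$ at time $t$;
\item {\bf light} vertices $\lambda\mathbf Q$, at times in $[0,t]$;
\item {\bf heavy} vertices, which are monomials of $\mathbf H(s)$ with $s\in[0,t]$, or of $\lambda\mathbf B$ with $s\in[-1,0]$;
\item counterterms $-\lambda\tilde\omega_s(W)\mathbf W$.
\end{itemize}
All valences are even and momentum is conserved at all vertices. For the root, both facts follow from those for the other vertices. A line runs from a creation leg at time $s'$ to an annihilation leg at time $s$, and carries
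\[
e^{-i\Phi_s(p)+i\Phi_{s'}(p)}g_0^\gtrless(p),\qquad g_0^>=1+n,\quad g_0^<=n.
\]
The sign $>$ applies when the annihilator stands to the left of the creator. A {\bf self-line}, which joins a vertex to itself, carries $g_0^<$.

For every order of the factors in the operator product, the momentum integrand without its phases is a Schwartz function. Indeed, lines with $g^<_0$ decay by themselves. Go through the product from left to right. Tameness gives decay in the creation momenta of a vertex at the price of a power of its annihilation momenta. Each of the latter either carries $g^<_0$ or is created further to the right.

To {\bf split} a light vertex means to replace it by two bivalent halves, each with one creation and one annihilation leg. This can be done in two ways, with {\bf momentum transfers} $p_1-p_3$ and $p_1-p_4$. A light vertex is {\bf separating} if one of its splittings disconnects the graph. In that case the transfer vanishes, and so does $\Omega$. The sum over all subgraphs that can hang on the half away from the root is then the vertex $\lambda\tilde\omega_s(W)\mathbf W$, which is cancelled by the counterterm. We may therefore omit all counterterms and all graphs with a separating vertex.

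A {\bf sunset} is a pair of light vertices joined by three lines. Its two outer legs are a creation and an annihilation leg, so it can be replaced by a single line. This neither creates nor removes separating vertices. Distinct sunsets are disjoint, so repeated replacement leads to a unique graph without sunsets, which we call a {\bf skeleton}.

Thus $\tilde\omega_t(A)$ is the sum over skeletons in which $g^\gtrless_0(p)$ is replaced by the sum $g^\gtrless(s,s',p)$ of all iterated sunset insertions. This is the usual self-consistent resummation, see e.g.\ \cite{Ber}. With products denoting convolution on the Keldysh contour from $0$ to $t$ and back, it reads
\begin{gather}
g=g_0-g_0\sigma g=g_0-g_0(\sigma-\sigma g\sigma)g_0,\label{eq:Dyson}\\
\sigma^\gtrless(s,s',p_1)=\frac{\lambda^2}2\int|U|^2e^{i(s-s')\Omega_\theta}\,g^\lessgtr(s',s,p_2)\,g^\gtrless(s,s',p_3)\,g^\gtrless(s,s',p_4)\,\di p_3\,\di p_4 .\label{eq:sigma}
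\end{gather}
In real time these are the Kadanoff--Baym equations
\begin{equation}\label{eq:KB}
\partial_sg^\gtrless(s,s')=-\int_0^s(\sigma^>-\sigma^<)(s,u)\,g^\gtrless(u,s')\,\di u+\int_0^{s'}\sigma^\gtrless(s,u)\,r(u,s')\,\di u,\qquad r=g^>-g^<,
\end{equation}
with $\overline{g^\gtrless(s,s')}=g^\gtrless(s',s)$ and $g^\gtrless(0,0)=g_0^\gtrless$. Negative time arguments of $g$ are to be replaced by $0$. It follows that $r(s,s)=1$, and that $\nu(s)=g^<(s,s)$ satisfies
\begin{equation}\label{eq:nu}
\dot\nu(s)=2\,\mathrm{Re}\int_0^s\big(\sigma^<(s,u)g^>(u,s)-\sigma^>(s,u)g^<(u,s)\big)\,\di u.
\end{equation}

Let $\cO$ be the space of smooth functions of $p$ with polynomially bounded derivatives. A family is bounded in $\cO$ if each derivative is bounded by a fixed polynomial.

\begin{lem}\label{le:KB}
The following hold, in $\cO$ for $g^>,\sigma^>$ and in $\cS$ otherwise.
\begin{itemize}
\item[(i)] $g^\gtrless=O(1)$, its first time derivatives are $O(\ep^2)$, and $\sigma^\gtrless(s,s')=O(\ep^2\jb{s-s'}^{-3})$.
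\item[(ii)] $\nu(s)=n(\lambda^2s)+O(\ep)$ for $s\ge0$.
\item[(iii)] $d(s,s'):=g^<(s,s')-r(s,s')\nu(s')=O(\ep^2)$ for $s\ge s'$.
\end{itemize}
\end{lem}

Part (iii) is a quantitative form of the ansatz of \cite{LSV}.

\begin{proof}
We use induction on the order in $z$.

(i) The bound on $\sigma$ follows from the bound on $g$ at lower orders, by \eqref{eq:sigma} and Lemma \ref{le:sunset}. Then \eqref{eq:KB} bounds the derivatives of $g$. In the equation for $g^<$, each term has a factor in $\cS$. Integration over times up to $\ep^{-2}$ bounds $g$.

(ii) Insert \eqref{eq:sigma} in \eqref{eq:nu}. By (i) and Lemma \ref{le:sunset}, replacing the time arguments of every $g$ by $(s,s)$ costs $O(\ep^4)$. Replacing $\theta$ by $0$ costs $O(\ep^3)$. Extending the integral to all $u<s$ costs $O(\ep^2\jb s^{-2})$. Since $2\,\mathrm{Re}\int_0^\infty e^{iu\Omega}\di u=2\pi\delta(\Omega)$ and $\int\dot\chi=1$, we obtain
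\[
\dot\nu=\lambda^2\cC[\nu]+O(\ep^3+\ep^2\jb s^{-2}).
\]
The integrated error is $O(\ep)$, and we compare with \eqref{eq:B} order by order.

(iii) Put $\gamma(s)=\int_0^s(\sigma^>-\sigma^<)(s,u)\,\di u$, which is $O(\ep^2)$ and starts at order $z^2$. For $s\ge s'$, (i) and \eqref{eq:KB} give $\partial_sg^\gtrless=-\gamma g^\gtrless+O(\ep^4+\ep^2\jb{s-s'}^{-2})$. The same equation then holds, in $\cS$, for $d=(1+\nu(s'))g^<-\nu(s')g^>$. Since $d(s',s')=0$, the claim follows.
\end{proof}

The skeletons that consist of the root and its self-lines add up to $\omega_{\nu(t)}(A)=\omega_{n(\lambda^2t)}(A)+O(\ep)$. So Proposition \ref{pr:red} follows from the next statement.

\begin{prop}\label{pr:skel}
Every skeleton with a vertex other than the root has amplitude $O(\ep^{1-})$.
\end{prop}

\subsection{Estimates away from forward scattering}\label{se:net}

Let $R=\ep^{-a}$, where $a>0$ is arbitrarily small. We write $X\preceq Y$ if $|X|\le C_aR^CY$, with an exponent $C$ that may depend on the graph and the kernels but not on $a$. Note that $\log T\preceq1$. It suffices to prove that the amplitudes are $\preceq\ep$.

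Fix a smooth radial function $0\le\zeta\le1$, equal to $1$ for $|p|\le1$ and to $0$ for $|p|\ge2$. Put $\rho(q)=|q|+\ep^2$. A {\bf superposition} is an integral against a complex measure of total variation $\preceq1$. For instance, $1-\zeta(q/\ep)$ is a superposition of plane waves $e^{iq\cdot y}$. We give creation legs the sign $+$ and annihilation legs the sign $-$.

\begin{defn}
A {\bf network} is a connected directed graph with even valences and the following data. Each line carries a factor $\zeta(p/R)e^{ip\cdot y}$, where $p$ is its momentum and $y\in\mathbb R^3$ depends on the line. Each vertex $v$ carries a constraint and a factor
\[
\sum\pm p_\ell=q_v,\qquad\int\exp\Big(i\sum\pm\Phi_s(p_\ell)\Big)\di b_v(s).
\]
The sums run over the legs of $v$, the $b_v$ are complex measures on $[-1,T]$, and $\sum_vq_v=0$. Each vertex is of one of three kinds.
\begin{itemize}
\item \emph{Light}: it has two legs of each sign, $q_v=0$, and $b_v$ lives on $[0,T]$ with density bounded by $\ep$. It carries an extra factor $1-\zeta(q/\ep)$ for each of its two momentum transfers $q$.
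\item \emph{Heavy}: either $b_v$ lives on $[0,T]$ with density bounded by $\ep^2$, or $b_v$ has total variation at most $\ep$.
\item \emph{Pinned}: $b_v$ is a unit point mass. One pinned vertex $o$ is distinguished. The others, called {\bf insertions}, have exactly one leg of each sign.
\end{itemize}
The value of the network is the integral of the product of all factors over the independent momenta. A vertex is {\bf charged} if its numbers of legs of the two signs differ.
\end{defn}

All estimates below are uniform in the $y$, $q_v$ and $b_v$, and all momenta are restricted to $|p|\le2R$.

The factor of a vertex is a function on the hyperplane defined by its constraint. Divide the legs into nonempty sets of inputs and outputs, and fix the signed sum $q$ of the input momenta. The factor is then the kernel of an operator from the $L^2$ space of the remaining input momenta to that of the remaining output momenta.

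\begin{lem}\label{le:vertex}
(i) The $L^2$ norm of every vertex factor is $\preceq1$. It is $\preceq\ep$ for a heavy vertex with two legs of the same sign.

(ii) All operator norms are $\preceq1$, uniformly in $q$.

(iii) For a light vertex with two inputs, the operator norm is $\preceq\ep$ if they have the same sign, and $\preceq\ep/\rho(q)$ otherwise.
\end{lem}

\begin{proof}
Heavy and pinned factors are bounded by the total variation of $b_v$, which is at most $1$, on a set of volume $\preceq1$. If $b_v$ has a density on $[0,T]$ and two legs have the same sign, freeze all other momenta. By Lemma \ref{le:smooth}(ii), the $L^2$ norm in the remaining momentum is $\preceq\|b_v\|_2$. This is at most $1$ for a light vertex and at most $\ep$ for a heavy vertex of the first type. This proves (i). Among any three legs two have the same sign, so it also proves (ii), except for light vertices with two inputs.

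In that case, expand the extra factors in plane waves, which act as unitary multipliers. The operator becomes $S_{\rm out}^*b_vS_{\rm in}$, where the operators $S$ map into $L^2(0,T)$ and their adjoints are those of Lemma \ref{le:smooth}(ii). This proves (iii). For inputs of opposite signs the operator vanishes unless $|q|\ge\ep$, which completes (ii).
\end{proof}

Let $X$ be a connected set of vertices. Multiply the factors of these vertices and of the lines between them, and integrate over the independent momenta inside $X$. The result is a function $\Psi_X$ of the momenta of the lines leaving $X$, defined on a hyperplane. If no line leaves $X$, it is a number.

\begin{lem}\label{le:contr}
Let $\Lambda$ be a network without self-lines and cut vertices. If $X$ is connected and $\Lambda-X$ is connected or empty, then the value of $\Lambda$ is $\preceq\|\Psi_X\|_2$.
\end{lem}

\begin{proof}
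Shrinking $X$ to one vertex gives a graph without cut vertices. The vertices of such a graph can be listed, starting from any given one, so that every vertex but the first has a neighbour before it and every vertex but the last has a neighbour after it \cite{LEC}. Start from $\Psi_X$ and add the vertices in this order, taking as inputs the lines that come from previous vertices. Freezing the momenta of the other open lines fixes the sum of the input momenta. So, by Lemma \ref{le:vertex}(ii), each step multiplies the $L^2$ norm by a factor $\preceq1$. The last step is a scalar product, which we bound by Lemma \ref{le:vertex}(i).
\end{proof}

We call an insertion {\bf traversed} if, on the supports of the measures $b_v$, it is later than one of its neighbours and earlier than the other.

\begin{prop}\label{pr:net}
Let $\Gamma$ be a network without separating light vertices.
\begin{itemize}
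\item[(i)] Its value is $\preceq1$.
\item[(ii)] Its value is $\preceq\ep$ if it has a charged heavy vertex.
\item[(iii)] Suppose that $\Gamma$ has a vertex other than $o$ and no sunset, that all insertions are traversed, and that every heavy vertex has two legs of the same sign outside its self-lines. Then its value is $\preceq\ep$.
\end{itemize}
\end{prop}

\begin{proof}
Light vertices have no self-lines, since they would be separating. Other self-lines give constants $\preceq1$, and we delete them. Because all valences are even, there are no bridges, and every vertex has an even number of legs in each block (maximal connected subgraph without cut vertices).

We prove (i) and (ii) together by induction on the number of blocks, the case $\Gamma=\{o\}$ being trivial. Choose a block $\Lambda$ and a vertex $w\in\Lambda$ such that no other vertex of $\Lambda$ is $o$ or a cut vertex of $\Gamma$. If $w$ is light, expand its extra factors in plane waves. Let $F(s)$ be the value of $\Lambda$ when $w$ is pinned at time $s$ and $q_w$ is chosen to balance the momenta in $\Lambda$. Then $\Gamma$ has the same value as the graph $\Gamma'$ obtained by deleting $\Lambda-w$, replacing $b_w$ by $Fb_w$ and adjusting $q_w$. Lemmas \ref{le:vertex}(i) and \ref{le:contr}, with $X$ a single vertex, give
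\begin{equation}\label{eq:F}
F\preceq1,\qquad F\preceq\ep\ \text{ if $\Lambda-w$ has a heavy vertex with two legs of the same sign.}
\end{equation}

Suppose that $w$ is light. It is not separating, so its two legs in $\Lambda$ have the same sign. Hence $\Lambda-w$ contains a charged vertex, which must be heavy, and $F\preceq\ep$. Up to a factor $\preceq1$, the vertex $w$ is then a charged heavy vertex of $\Gamma'$. By induction the value is $\preceq\ep$.

If $w$ is not light, (i) follows from \eqref{eq:F} and induction. For (ii), either $\Lambda-w$ contains a charged vertex and $F\preceq\ep$, or all charges are unchanged in $\Gamma'$.

We turn to (iii). By the above, we may assume that $w$ is not light and that $\Lambda-w$ consists of light vertices and insertions. It suffices to show that $F(s)\preceq\ep$ on the support of $b_w$. A {\bf strand} is a maximal path whose inner vertices are insertions. Time is monotone along a strand, so no strand is closed. Replace each strand by one line and apply Lemma \ref{le:graph}. To the resulting set $X$ add the insertions on the strands between its vertices. By Lemma \ref{le:contr}, it remains to prove $\|\Psi_X\|_2\preceq\ep$ in the three cases of Lemma \ref{le:graph}.

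\emph{Cases (a) and (b).} Two vertices, at times $s_1$ and $s_2$, are joined by at least three strands. Two of these strands have the same direction. Integrate first over the momentum that circulates around these two. By monotonicity, the time differences along all their lines have the same sign. Lemma \ref{le:smooth}(i) bounds the integral by $\preceq\jb{s_1-s_2}^{-3/2}$, uniformly in the other momenta.

In case (a), one vertex is pinned and the other is light, so
\[
\Psi_X\preceq\ep\int\jb{s_1-s_2}^{-3/2}\di s_1\preceq\ep.
\]
In case (b), both are light. They do not form a sunset, so one of the three strands contains an insertion. Its fixed time $s_0$ lies between $s_1$ and $s_2$. Hence
\[
\Psi_X\preceq\ep^2\int_{0<s_1<s_0<s_2<T}\jb{s_1-s_2}^{-3/2}\di s_1\di s_2\preceq\ep^2T^{1/2}=\ep .
\]

\emph{Case (c).} The light vertices $v_1,\dots,v_j$ form an induced cycle, with $j\ge2$. Add them in this order, as in Lemma \ref{le:contr}. The insertions act by bounded multipliers and constant shifts of momentum. The vertices $v_2,\dots,v_{j-1}$ have one input each, and $v_j$ has two. If these two have the same sign, Lemma \ref{le:vertex}(iii) gives the claim. Otherwise we must show that the function obtained before adding $v_j$ still has norm $\preceq1$ after multiplication by $\rho(q)^{-1}$.

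Let $p'$ be the momentum of the leg of $v_{j-1}$ that leads to $v_j$, and let $p$ be that of its other leg on the cycle. Then $\pm q=p'-k_0$. For $j\ge3$, the vector $k_0$ is determined by a line that is frozen when $v_{j-1}$ is added. For $j=2$ it is determined by $p$. Fix $p$ and $p'$, and apply Lemma \ref{le:smooth}(ii) to the two other legs of $v_{j-1}$. If they have opposite signs, their momenta differ by $\pm(p-p')$. At fixed $p$, the squared weighted norm of $v_{j-1}$ is therefore
\[
\preceq\int_{|p'|\le2R}\frac{1+\rho(p'-p)^{-1}}{\rho(p'-k_0)^2}\,\di p'\preceq1,
\]
by H\"older's inequality and $\int_{|q|\le1}\rho(q)^{-3}\di q\le C\log T$. This proves (iii).
\end{proof}

\subsection{Forward scattering and the estimate of a skeleton}

\begin{proof}[Proof of Proposition \ref{pr:skel}]
\emph{Step 1: momentum cutoff.} By Lemma \ref{le:KB}(i), the dressed integrand is still rapidly decreasing, uniformly in the times. The volume of the time integration is a power of $T$. So we may insert $\zeta(p/R)$ on every line, with an error smaller than any power of $\ep$.

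\emph{Step 2: commutators.} Decompose the time integral according to which end of each line is later. Call a line {\bf upward} at its earlier end. Whether it carries $g^>$ or $g^<$ depends only on the side on which its earlier end stands in the commutator, that is, on the branch of the contour of that end. The sum over sides therefore gives, up to powers of $i$ and the self-lines,
\[
\prod_{v\ne\text{root}}(P_v^+-P_v^-).
\]
Here $P_v^\pm$ is the product of the functions $g^\gtrless$ of the upward lines at $v$, when $v$ stands on the left or on the right. The factor of $v$ vanishes if $v$ has no upward line.

\emph{Step 3: splitting.} At each light vertex, with transfers $q$ and $q'$, insert
\[
1=\zeta(q/\ep)+\big(1-\zeta(q/\ep)\big)\zeta(q'/\ep)+\big(1-\zeta(q/\ep)\big)\big(1-\zeta(q'/\ep)\big).
\]
In the first term split the vertex along $q$, and in the second along $q'$. Then, as long as some component has a separating light vertex, split that vertex so as to disconnect the component. By momentum conservation, its transfer is a signed sum of the previous ones. So every split vertex has a transfer of size at most $C\ep$.

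At a split vertex, $P^\pm=P_1^\pm P_2^\pm$ is a product over the two halves, and
\[
P^+-P^-=(P_1^+-P_1^-)P_2^++P_1^-(P_2^+-P_2^-).
\]
We treat the two terms separately. The half that carries the difference is the {\bf receiver}, and the other half is the {\bf source}. We also call the root a source. In a nonzero term, every vertex that is not a source has an upward line. Hence every component contains a source, namely its latest vertex. Call a component {\bf simple} if it has exactly one source and at least one other vertex.

Now fix the times and the transfers of the split vertices. Fix also the time of each heavy vertex that has, outside its self-lines, exactly one leg of each sign. The integrals over these last times have weight $\preceq1$. Expand the kernels and the remaining cutoffs of the split vertices in plane waves. The amplitude becomes a superposition of products over the components.

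\emph{Step 4: every component is $\preceq1$.} We write it as a superposition of networks, with one of its sources as $o$, and apply Proposition \ref{pr:net}(i). Three kinds of factors have to be decomposed.

A smooth function of momenta with polynomially bounded derivatives is, for $|p|\le2R$, a superposition of plane waves. To see this, cut it off smoothly and expand it in a Fourier series on a cube of side comparable to $R$. If it also depends on one time, with uniform bounds, the coefficients are bounded functions of that time and are absorbed in $b_v$. This covers the vertex kernels, the self-lines and the lines with a pinned end.

For the other lines, use the last expression in \eqref{eq:Dyson}. By Lemma \ref{le:KB}(i), $\sigma-\sigma g\sigma$ is absolutely integrable in its two times, with integral bounded in $\cO$. The times $s$ and $s'$ enter separately, through the step functions in the two outer factors $g_0$. So $g^\gtrless(s,s',p)$ is a superposition of products $f_1(s)f_2(s')e^{ip\cdot y}$ with $|f_j|\le1$.

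Finally, there are the conditions $s<s'$ from Step 2. If one of the times is fixed, we absorb the condition in the measure of the other vertex. If both are integrated, let $\mathcal I_j$ be the partition of $[-1,T]$ into $2^j$ equal intervals $I$, with left and right halves $I'$ and $I''$. With independent random signs $e_I$, almost everywhere
\[
1_{s<s'}=\sum_{j\ge0}\mathbb E\Big[\sum_{I\in\mathcal I_j}e_I1_{I'}(s)\sum_{I\in\mathcal I_j}e_I1_{I''}(s')\Big].
\]
The terms with $j\le J\log_2T$ form a superposition of products of bounded functions. The rest is supported in $|s-s'|\le2T^{1-J}$, and is negligible if $J$ is large enough.

\emph{Step 5: every simple component is $\preceq\ep$.} Its insertions are receivers or heavy vertices with fixed time. Each of them carries a difference $P^+-P^-$ and has an upward line.

Suppose that one of them, at time $s_0$, has two upward lines. Let these have momenta $k,k'$ and end at times $s_1,s_2$. Then $|k-k'|\le C\ep$, and
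\begin{align*}
P^+-P^-&=g^<(s_1,s_0,k)\,\overline{g^>(s_2,s_0,k')}-g^>(s_1,s_0,k)\,\overline{g^<(s_2,s_0,k')}\\
&=r_1\bar r_2\,\big(\nu(s_0,k)-\nu(s_0,k')\big)+d_1\bar r_2-r_1\bar d_2 ,
\end{align*}
where the indices $1$ and $2$ stand for the arguments $(s_1,s_0,k)$ and $(s_2,s_0,k')$. By Lemma \ref{le:KB}, each term contains a factor that is $O(\ep)$ in $\cS$. We extract $\ep$ and apply Step 4.

Otherwise all insertions are traversed. The component has no sunset, because the skeleton has none. Each heavy vertex whose time was not fixed has two legs of the same sign outside its self-lines. So Proposition \ref{pr:net}(iii) applies to the networks of Step 4.

\emph{Step 6: counting.} If no vertex is split, the skeleton is one simple component and we are done. Otherwise let $S\ge1$ be the number of split vertices. Form the connected graph whose nodes are the components and whose edges are the split vertices. It has no bridge, because the skeleton has no separating vertex. In particular, it has $l\ge1$ independent cycles, and every component with exactly one source is simple.

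Among the components that do not contain the root, let $M_1$ have one source and let $M_2$ have several. Then $l=S-M_1-M_2$. Each split vertex provides one source, so $S\ge M_1+2M_2$, that is,
\[
l\ge M_2.
\]
Exactly $l$ of the transfers are independent, and their integration gives $C\ep^{3l}$. Each split vertex gives $\ep T=\ep^{-1}$, from its coupling constant and its time integral. By Steps 4 and 5 the components give $\preceq\ep^{M_1}$. Altogether the amplitude is
\[
\preceq\ep^{3l-S+M_1}=\ep^{2l-M_2}\le\ep^l\le\ep .\qedhere
\]
\end{proof}

This completes the proofs of Proposition \ref{pr:red} and Theorem \ref{th:main}.

\section{Applications}\label{se:appl}

\subsection{The weak coupling limit}

We now give $\lambda$ a real value and solve the gap equation for the truncated series $\omega_t^{\eta,N}=\sum_{j\le N}\lambda^j\omega_t^{\eta,(j)}$.

\begin{cor}\label{co:kin}
Let $n\in\cS$ be nonnegative. For every $N$ and $\lambda>0$, the equation $\eta(t)=\lambda(\mu+\omega_t^{\eta,N}(W))$ has a unique continuous solution on $[0,\infty)$. For this solution, $A\in\cT[[\lambda]]$ and $\xi_0,\delta>0$,
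\[
\sup_{0\le\xi\le\xi_0}\Big|\omega^{\eta,N}_{\xi/\lambda^2}(A)-\sum_{2k\le N}c_{2k}(A_0)\xi^k\Big|=O(\lambda^{1-\delta})\qquad\text{as }\lambda\to0 .
\]
Consequently, with $n(\xi)$ the solution of the Boltzmann equation,
\[
\lim_{N\to\infty}\lim_{\lambda\to0}\omega^{\eta,N}_{\xi/\lambda^2}(A)=\omega_{n(\xi)}(A_0),\qquad0\le\xi<\xi_* .
\]
\end{cor}

\begin{proof}
The function $\eta$ enters $\omega_t^{\eta,N}(W)$ only through the phases $\Phi_s$ with $s\le t$, which multiply Schwartz integrands. On bounded time intervals, this real quantity is therefore bounded uniformly in $\eta$, and it changes by at most $C\int_0^t|\eta-\eta'|$ when $\eta$ is replaced by $\eta'$. Picard iteration gives a unique global solution.

Let $T=\xi_0\lambda^{-2}$ and $C_0=|\mu|+\sum_{2k\le N}|c_{2k}(W)|\xi_0^k$. Suppose that $|\eta|\le(C_0+1)\lambda$ on $[0,t_1]$, with $t_1\le T$. Apply Theorem \ref{th:main} to the function that equals $\eta$ up to $t_1$ and is constant afterwards. It gives $|\eta|\le(C_0+o(1))\lambda$ on $[0,t_1]$, uniformly in $t_1$. By continuity, the assumed bound holds on all of $[0,T]$ when $\lambda$ is small. Theorem \ref{th:main} now gives the estimate, and Proposition \ref{pr:B} gives the limit.
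\end{proof}

The limit state is quasifree. So the factorisation of correlations, which is postulated in the usual derivations of \eqref{eq:B}, is here a consequence of the dynamics.

\subsection{Equilibrium backgrounds}

Choose $\mu=-\omega_n(W)$, which amounts to normal ordering $\phi^4$ with respect to the background state. Let $\omega_t^{(N)}(A)$ be the coefficient of $\lambda^N$ in the ordinary series $\omega_n(\tau_t^V(A))$, in the adiabatic limit and with no resummation.

\begin{cor}\label{co:eq}
Let $n\in\cS$ be strictly positive, with $\log n$ polynomially bounded. The following are equivalent.
\begin{itemize}
\item[(i)] $n$ is a Bose--Einstein distribution: $n(p)=(e^{\beta E(p)+\beta'\cdot p+\beta''}-1)^{-1}$ with constants $\beta,\beta''\in\mathbb R$ and $\beta'\in\mathbb R^3$.
\item[(ii)] $\omega_t^{(N)}(A)=O(t^{(N-1)/2+\delta})$ as $t\to\infty$, for all $A\in\cA$, $N\ge1$ and $\delta>0$.
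\item[(iii)] $\omega_t^{(2)}(A)=o(t)$ as $t\to\infty$, for all $A\in\cA$.
\end{itemize}
\end{cor}

\begin{proof}
By \eqref{eq:dress}, $\tilde\omega_t=\omega_n\circ\tau^V_t\circ e^{\lambda D_B}$ solves \eqref{eq:red} with $\eta=0$ and
\[
H(t)=K'+\lambda\big(\tilde\omega_t(W)-\omega_n(W)\big)W .
\]
If (i) holds, then $\cC[n]=0$ and $n(\xi)=n$. The conclusion of Proposition \ref{pr:red} up to order $N-1$ then gives its hypothesis up to order $N$. By induction we obtain (ii), which implies (iii).

For arbitrary $n$ the same induction reaches $N=2$, because $n(\lambda^2t)-n$ starts at second order. Thus $\omega_t^{(2)}(A)=c_2(A)t+o(t)$. Assume (iii), and take $A={:}\phi(u)^2{:}$ with a real test function $u$. Then $\int\cC[n]\,|\hat u|^2E^{-1}\di p=0$, with $\hat u$ restricted to the positive mass shell. These restrictions are dense in $\cS$, so $\cC[n]=0$.

Integrate \eqref{eq:C} against $\psi=\log(1+1/n)$ and symmetrise. The integrand becomes a positive multiple of $(G-G')\log(G/G')\ge0$, where $G$ and $G'$ are the two products in the square bracket. So $\psi_1+\psi_2=\psi_3+\psi_4$ for all collisions that conserve energy and momentum. A smooth function with this property is affine in $(E,p)$ \cite{CK}, which is (i).
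\end{proof}

\begin{rem}
On a KMS background, the linear growth of the loop diagram found in \cite[Section 4.3]{GPS} is therefore cancelled by the other second order terms. We do not claim that the exponent in (ii) is optimal. A chemical potential is allowed in (i) because the collisions in \eqref{eq:C} conserve the particle number.
\end{rem}

\begin{rem}
If $\cC[n]\ne0$, the exponent $N/2$ in Theorem \ref{th:main} is attained, for suitable observables, at infinitely many orders. Otherwise $n(\xi)$ would be a nonconstant polynomial. The Boltzmann equation preserves positivity and $\int n\,\di p$, so its top coefficient would be nonnegative with zero integral.
\end{rem}

\appendix
\section{Technical Propositions and Lemmata}

\subsection{Oscillatory integrals}

We have $\nabla^2E\ge m^2E^{-3}$ and $\|\nabla^2E^{-1}\|\le2E^{-3}$. Hence
\begin{equation}\label{eq:convex}
\nabla^2E_\theta\ge\tfrac12m^2E^{-3}\qquad\text{for }|\theta|\le m^2/2 .
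\end{equation}
Moreover, all derivatives of $E_\theta$ of positive order are bounded.

\begin{lem}\label{le:sunset}
Let $F(p_1,p_3,p_4)$ be smooth. Suppose that for all $\alpha$ and $L$ there are $C,M$ with $|\partial^\alpha F|\le C\jb{(p_3,p_4)}^{-L}\jb{p_1}^M$. Put
\[
I(s,\theta,p_1)=\int e^{is\Omega_\theta}F\,\di p_3\,\di p_4,\qquad p_2=p_3+p_4-p_1.
\]
Then $\jb s^3I$ and $\jb s^3\partial_\theta I$ are bounded in $\cO$, for $s\in\mathbb R$ and $|\theta|\le m^2/2$. If $F$ is a Schwartz function, they are bounded in $\cS$. The bounds depend only on those of $F$.
\end{lem}

\begin{proof}
Write $p_1=p$, $p_3=p+k$ and $p_4=p+l$. Then
\[
\Omega_\theta=k\cdot x,\qquad x=\int_0^1\big(\nabla E_\theta(p+uk+l)-\nabla E_\theta(p+uk)\big)\,\di u .
\]
By \eqref{eq:convex}, $\partial x/\partial l$ is symmetric and bounded below by $c\jb{(p,k,l)}^{-3}$. So $l\mapsto x$ is a diffeomorphism onto an open subset of a fixed ball. The derivatives of its inverse, including those in $\theta$, $p$ and $k$, are polynomially bounded in $(p,k,l)$.

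Let $\tilde F=F\,|\det\partial l/\partial x|$, regarded as a function of $(\theta,p,k,x)$. At the boundary of its domain $|l|\to\infty$, so $\tilde F$ vanishes there with all its derivatives. Its extension by zero is therefore smooth. It decreases rapidly in $k$, and has the same kind of bounds in $p$ as $F$. Now
\[
I=\int e^{isk\cdot x}\tilde F\,\di k\,\di x ,
\]
and the phase depends neither on $p$ nor on $\theta$. The integral over $k$ is $O(\jb{sx}^{-4})$, and its integral over $x$ is $O(\jb s^{-3})$. The same holds for all derivatives in $p$ and $\theta$.
\end{proof}

In the next lemma we use the notation of Section \ref{se:net}.

\begin{lem}\label{le:smooth}
(i) Let $\Delta_j$ be finitely many real numbers of one sign, $\Delta=\sum|\Delta_j|$ and $|\theta_j|\le m^2/2$. Uniformly in $y$ and $k_j$,
\[
\int e^{iy\cdot k}\prod_je^{i\Delta_jE_{\theta_j}(k-k_j)}\,\zeta\big((k-k_j)/R\big)\,\di k\preceq\jb\Delta^{-3/2}.
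\]
(ii) For $b\in L^2(0,T)$ and $q\in\mathbb R^3$,
\[
\int_{|k|,|k-q|\le2R}\Big|\int_0^Tb(s)\,e^{i(\Phi_s(k)\pm\Phi_s(k-q))}\,\di s\Big|^2\di k\preceq
\begin{cases}\|b\|_2^2&\text{for the sign }+,\\ \rho(q)^{-1}\|b\|_2^2&\text{for the sign }-.\end{cases}
\]
\end{lem}

\begin{proof}
(i) We may assume that $\Delta\ge1$ and that the amplitude is not identically zero. Write the phase as $\pm\Delta\varphi$ with $\varphi$ convex. On the ball $|k-k_1|\le2R$, the derivatives of $\varphi$ of order at least two are bounded, and $\nabla^2\varphi\ge cR^{-3}$ by \eqref{eq:convex}. If $k_*$ minimises $\varphi$ on this ball, then $|\nabla\varphi(k)|\ge cR^{-3}|k-k_*|$. The region $|k-k_*|\le2\Delta^{-1/2}$, cut out smoothly, contributes $O(\Delta^{-3/2})$. On the rest, two integrations by parts give
\[
\preceq\Delta^{-2}\int_{|k-k_*|\ge\Delta^{-1/2}}|k-k_*|^{-4}\,\di k\preceq\Delta^{-3/2}.
\]

(ii) Majorise the indicator function of the domain by $\zeta(k/2R)\zeta((k-q)/2R)$ and expand the square. We obtain a quadratic form in $b$ with kernel
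\[
\int e^{i(s-s')(E_\theta(k)\pm E_\theta(k-q))}\,\zeta(k/2R)\,\zeta((k-q)/2R)\,\di k,
\]
where $\theta$ depends on $s$ and $s'$. For the sign $+$, this is $\preceq\jb{s-s'}^{-3/2}$ by (i). For the sign $-$, all derivatives of $E_\theta(k)-E_\theta(k-q)$ are $O(|q|)$, and its derivative in the direction of $q$ is at least $cR^{-3}|q|$. Two integrations by parts give $\preceq\jb{|q|(s-s')}^{-2}$. The integral of this over $s\in[0,T]$ is at most $C\min(T,|q|^{-1})\le2C/\rho(q)$. Schur's test gives both claims.
\end{proof}

\subsection{A lemma on graphs}

The following is a variant, for multigraphs, of the existence of non-separating induced cycles. The maximality argument is that of \cite{TT}. Two parallel lines count as a cycle.

\begin{lem}\label{le:graph}
Let $\Lambda$ be a connected multigraph with at least two vertices and without self-lines or cut vertices. Suppose that all vertices other than $w$ have valence four. Then there is a set $X$ of vertices such that $\Lambda-X$ is connected or empty, and one of the following holds.
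\begin{itemize}
\item[(a)] $X$ consists of $w$ and a vertex joined to $w$ by at least three lines.
\item[(b)] $X$ consists of two vertices other than $w$, joined by three lines.
\item[(c)] $w\notin X$, and the subgraph induced by $X$ is a cycle.
\end{itemize}
\end{lem}

\begin{proof}
The graph $\Lambda-w$ is connected. If it is a tree, a leaf of it, or its only vertex, gives (a).

Otherwise choose a cycle $Z$ avoiding $w$ such that the component $Y$ of $\Lambda-Z$ containing $w$ is as large as possible. Let $X=\Lambda-Y$. Call a vertex of $X$ attached if it has a neighbour in $Y$. By maximality, every cycle in $X$ passes through all attached vertices. There are at least two of them, say $v$ and $v'$, since $\Lambda$ has no cut vertex. In particular, $X-v$ is a forest. Every vertex has valence at least two in $X$, because it either lies on $Z$ or is not attached.

Suppose that $x\in X$ is not attached. Each of its four lines can be continued, without backtracking, to a path in $X$ that ends at $v$. These paths are internally disjoint, since $X-v$ is a forest. At most one of them contains $v'$, so two others form a cycle that misses $v'$. This is a contradiction.

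Thus all vertices of $X$ are attached, and every cycle in $X$ contains all of them. If $X$ has at least three vertices, a line of $X$ outside $Z$ would create a shorter cycle, so (c) holds. If $X$ has two vertices, they are joined by two or three lines, which gives (c) or (b).
\end{proof}

\subsection{Proof of Proposition \ref{pr:B}}\label{ap:B}

We can write $\cC[n]=\frac12\int_{\mathbb R}\di s\int e^{is\Omega}|U|^2[\cdots]\,\di p_3\,\di p_4$, with the square bracket of \eqref{eq:C}. The function $|U|^2[\cdots]$ is a Schwartz function, so the first claim follows from Lemma \ref{le:sunset}.

The square bracket equals $n_3n_4(1+n_1+n_2)-n_1n_2(1+n_3+n_4)$. We use two phase space bounds. The first is at fixed $p_1,p_2$ and is computed in the centre of mass frame. The second is at fixed $p_1,p_3$, holds for $G\ge0$, and is computed in polar coordinates about $p_1-p_3$:
\[
\int\frac{\delta(\Omega)\,\di p_3}{E_3E_4}\le2\pi,\qquad\int\frac{\delta(\Omega)\,G(E_4)\,\di p_4}{E_2E_4}\le\frac{2\pi}{|p_1-p_3|}\int G(E)\,\di E .
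\]
Let $L\ge3$. By the first bound, the terms containing $n_1n_2$ contribute at most $C|n_1|\,\|n\|_3(1+\|n\|_3)$. In the terms containing $n_3n_4$ we may assume $E_4\ge E_3$ by symmetry, and then $E_4\ge E_1/2$. By the second bound they contribute at most
\[
C_L\|n\|_L\|n\|_3(1+\|n\|_3)\,E_1^{-L}\int\frac{\di p_3}{E_3^4\,|p_1-p_3|},
\]
and the last integral is bounded uniformly in $p_1$. Hence, also for complex $n$,
\[
\|\cC[n]\|_L\le C_L\|n\|_L\|n\|_3(1+\|n\|_3).
\]
So $\cC$ is a bounded polynomial map on each Banach space of Borel functions with norm $\|\cdot\|_L$. For $L=3$, equation \eqref{eq:B} has a bounded holomorphic solution in some disc $|\xi|<\xi_*$. The estimate is linear in $\|n\|_L$. By Gronwall's inequality along rays, the local holomorphic solution for the norm $\|\cdot\|_L$ therefore extends to the same disc. Its Taylor series converges there and coincides with the formal solution. \qed

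\begin{thebibliography}{MNST26}\small
\bibitem[Akh14]{Akh} E.~T. Akhmedov, Lecture notes on interacting quantum fields in de Sitter space, Int. J. Mod. Phys. D 23 (2014) 1430001.
\bibitem[BCEP08]{BCEP} D. Benedetto, F. Castella, R. Esposito, M. Pulvirenti, From the $N$-body Schr\"odinger equation to the quantum Boltzmann equation: a term-by-term convergence result in the weak coupling regime, Commun. Math. Phys. 277 (2008) 1.
\bibitem[Ber04]{Ber} J. Berges, Introduction to nonequilibrium quantum field theory, arXiv:hep-ph/0409233.
\bibitem[BF00]{BF} R. Brunetti, K. Fredenhagen, Microlocal analysis and interacting quantum field theories: renormalization on physical backgrounds, Commun. Math. Phys. 208 (2000) 623.
\bibitem[BVW00]{BVW} D. Boyanovsky, H.~J. de Vega, S.-Y. Wang, Dynamical renormalization group approach to quantum kinetics in scalar and gauge theories, Phys. Rev. D 61 (2000) 065006.
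\bibitem[CH88]{CH} E. Calzetta, B.~L. Hu, Nonequilibrium quantum fields: closed-time-path effective action, Wigner function, and Boltzmann equation, Phys. Rev. D 37 (1988) 2878.
\bibitem[CK99]{CK} C. Cercignani, G.~M. Kremer, On relativistic collisional invariants, J. Stat. Phys. 96 (1999) 439.
\bibitem[DFP18]{DFP} N. Drago, F. Faldino, N. Pinamonti, On the stability of KMS states in perturbative algebraic quantum field theories, Commun. Math. Phys. 357 (2018) 267.
\bibitem[DH23a]{DH1} Y. Deng, Z. Hani, Full derivation of the wave kinetic equation, Invent. Math. 233 (2023) 543.
\bibitem[DH23b]{DH2} Y. Deng, Z. Hani, Derivation of the wave kinetic equation: full range of scaling laws, arXiv:2301.07063.
\bibitem[DHP17]{DHP} N. Drago, T.-P. Hack, N. Pinamonti, The generalised principle of perturbative agreement and the thermal mass, Ann. Henri Poincar\'e 18 (2017) 807.
\bibitem[DNY22]{DNY} Y. Deng, A.~R. Nahmod, H. Yue, Random tensors, propagation of randomness, and nonlinear dispersive equations, Invent. Math. 228 (2022) 539.
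\bibitem[EG73]{EG} H. Epstein, V. Glaser, The role of locality in perturbation theory, Ann. Inst. H. Poincar\'e A 19 (1973) 211.
\bibitem[ESY04]{ESY} L. Erd\H os, M. Salmhofer, H.-T. Yau, On the quantum Boltzmann equation, J. Stat. Phys. 116 (2004) 367.
\bibitem[FL14]{FL} K. Fredenhagen, F. Lindner, Construction of KMS states in perturbative QFT and renormalized Hamiltonian dynamics, Commun. Math. Phys. 332 (2014) 895.
\bibitem[GPS23]{GPS} S. Galanda, N. Pinamonti, L. Sangaletti, Secular growths and their relation to equilibrium states in perturbative QFT, arXiv:2312.00556.
\bibitem[GS58]{GS} O.~W. Greenberg, S.~S. Schweber, Clothed particle operators in simple models of quantum field theory, Nuovo Cimento 8 (1958) 378.
\bibitem[HL10]{HL} S. Hollands, G. Leiler, On the derivation of the Boltzmann equation in quantum field theory: flat spacetime, arXiv:1003.1621.
\bibitem[Hug83]{Hug} N.~M. Hugenholtz, Derivation of the Boltzmann equation for a Fermi gas, J. Stat. Phys. 32 (1983) 231.
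\bibitem[Kat66]{Kato} T. Kato, Wave operators and similarity for some non-selfadjoint operators, Math. Ann. 162 (1966) 258.
\bibitem[LEC67]{LEC} A. Lempel, S. Even, I. Cederbaum, An algorithm for planarity testing of graphs, in: Theory of Graphs (Rome, 1966), Gordon and Breach, 1967, 215.
\bibitem[LS09]{LS09} J. Lukkarinen, H. Spohn, Not to normal order: notes on the kinetic limit for weakly interacting quantum fluids, J. Stat. Phys. 134 (2009) 1133.
\bibitem[LS11]{LS11} J. Lukkarinen, H. Spohn, Weakly nonlinear Schr\"odinger equation with random initial data, Invent. Math. 183 (2011) 79.
\bibitem[LSV86]{LSV} P. Lipavsk\'y, V. \v Spi\v cka, B. Velick\'y, Generalized Kadanoff--Baym ansatz for deriving quantum transport equations, Phys. Rev. B 34 (1986) 6933.
\bibitem[MNST26]{MNST} P.~S. Madsen, P.~T. Nam, H. Spohn, M.-B. Tran, On the asymptotic behavior at the kinetic time of a weakly interacting Fermi gas, arXiv:2605.13499.
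\bibitem[TT81]{TT} C. Thomassen, B. Toft, Non-separating induced cycles in graphs, J. Combin. Theory B 31 (1981) 199.
\end{thebibliography}

\end{document}
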